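\documentclass[11pt]{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bdry}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ct}{\underline{c}}
\newcommand{\s}{\vskip.1in}
\newcommand{\n}{\noindent}

\begin{document}
\title[No virtual symplectic fillings]{Universally tight contact structures with no virtual symplectic fillings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct universally tight contact structures on closed hyperbolic 3-manifolds, none of whose finite covers has a weak symplectic filling.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Gromov \cite{Gromov} and Eliashberg \cite{El90}, a contact 3-manifold which bounds a symplectic 4-manifold is tight. For some years it seemed possible that fillings account for all tight contact structures. Etnyre and Honda \cite{EH} showed that they do not, and Lisca and Stipsicz \cite{LS} soon found infinitely many more counterexamples. The examples of \cite{EH} become overtwisted in a finite cover, and that paper ends by asking whether every {\it universally} tight contact structure is semi-fillable.

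As posed, the question has a negative answer. Ghiggini and Honda \cite{GH} proved that Giroux torsion along a separating torus rules out weak fillings. Niederkr\"uger and Wendl \cite{NW} and Massot \cite{Massot} gave examples without Giroux torsion, and Baldwin and Etnyre \cite{BE} gave hyperbolic ones. However, universal tightness is unaffected by passing to or from a finite cover, whereas these obstructions are sensitive to it. For instance, a separating incompressible torus has nonseparating lifts, and Giroux torsion along a nonseparating torus is compatible with weak fillability \cite{Gi94}. So fillings might still account for universal tightness {\it virtually}: every universally tight contact structure might have a fillable finite cover, much as every closed hyperbolic 3-manifold has a fibered one \cite{Agol}. To our knowledge, none of the earlier examples has been shown to contradict this. Our main result does.

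\begin{thm}\label{main}
There is a closed hyperbolic 3-manifold $N$ with a contact structure $\xi$ such that:
\begin{enumerate}
\item $\xi$ has a Reeb vector field without contractible closed orbits, and hence is universally tight;
\item the pullback of $\xi$ to every finite cover of $N$ has vanishing Ozsv\'ath--Szab\'o invariant with fully twisted coefficients, and hence is not weakly symplectically semi-fillable.
\end{enumerate}
Such manifolds $N$ occur in infinitely many commensurability classes.
\end{thm}

Thus neither fillings nor the Heegaard Floer contact invariant detect universal tightness, even when all finite covers and all twisted coefficients are allowed.

The obstruction is a parity. We first exhibit it on explicit graph manifolds $M_p$, each made from $p$ copies of a cover of the unit tangent bundle of a hyperbolic surface with boundary.

\begin{thm}\label{parity}
For every $p\geq 2$, the contact manifold $(M_p,\xi_p)$ of Section~\ref{mainresult} is universally tight. If $p$ is even, all of its finite covers are weakly fillable. If $p$ is odd, none of them is.
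\end{thm}

Here is the idea for odd $p$. A relation in sutured Floer homology, due to Honda, Kazez and Mati\'c \cite{HKM}, forces a fillable contact structure to make a binary choice on each solid torus of a certain kind. (Massot \cite{Massot} used this relation to prove vanishing theorems on Seifert fibered spaces.) Convex surfaces running between such solid tori tie the choices together. We arrange a closed chain of solid tori along which the choice must change exactly $p$ times. The chain is null-homotopic, so it cannot be unwrapped in a cover. The manifolds of Theorem~\ref{main} are covers of $M_3$ branched away from this configuration.

\s\n
{\it Remark on terminology.} Finite covers are connected and include the trivial cover. They are unbranched unless we say otherwise.

\section{Background and preliminary notions}

Section~\ref{first} fixes terminology, and Section~\ref{fillings} collects the facts about fillings that we use. In Section~\ref{tubes} we describe the binary choice mentioned above.

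\subsection{Contact structures and convex surfaces}\label{first}
Contact structures are cooriented, and positive unless stated otherwise. A contact form on a closed 3-manifold is {\it hypertight} if its Reeb vector field has no contractible closed orbit. Its pullbacks to finite covers are then hypertight, and therefore tight by Hofer's theorem \cite{Hofer}. The fundamental groups in this paper are residually finite \cite{Hempel}, so an overtwisted disk in the universal cover would embed in a finite cover. Hence hypertight forms define universally tight structures.

Let $F$ be a compact surface with nonempty Legendrian boundary. It is {\it convex} if some contact vector field $v$ is transverse to it, and its {\it dividing set} consists of the points where $v$ is tangent to the contact structure \cite{Gi91}. We need one half of {\it Giroux's criterion} (see \cite{Honda}): if a closed component of the dividing set bounds a disk in $F$, then the contact structure is overtwisted.

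\subsection{Symplectic fillings}\label{fillings}
A {\it weak filling} of $(M,\xi)$ is a compact symplectic 4-manifold $(X,\omega)$ with oriented boundary $M$ and $\omega|_\xi>0$. A component of a weakly fillable contact manifold is called {\it weakly semi-fillable}. Such a component is itself weakly fillable \cite{El04,Et04}, so we do not distinguish the two notions.

\begin{lem}[Eliashberg--Thurston \cite{ET}]\label{transverse}
Let $\alpha$ be a contact form on a closed 3-manifold $M$. Suppose there is a 1-form $\beta$ of class $C^2$ which satisfies $\beta\wedge d\beta\leq 0$ and is positive on the Reeb field of $\alpha$. Then $\ker\alpha$ is weakly fillable.
\end{lem}

\begin{proof}
The form $d\alpha$ is nondegenerate on $\ker\beta$, so $\ker\beta$ has no closed integral surface. By the approximation theorem of \cite{ET}, it is $C^0$-close to a negative contact structure $\xi_-$. Then $([0,1]\times M, d(e^\tau\alpha))$ is a weak filling of $(M,\ker\alpha)\sqcup(-M,\xi_-)$.
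\end{proof}

Write $\ct(\xi)\in\widehat{HF}(-M;\Z[H_2(M)])$ for the contact invariant with fully twisted coefficients. It is defined up to multiplication by a unit.

\begin{thm}[Ozsv\'ath--Szab\'o \cite{OS04,OS05}]\label{OS}
If $\xi$ is overtwisted, then $\ct(\xi)=0$. If $\xi$ is weakly fillable, then $\ct(\xi)\neq0$.
\end{thm}

\subsection{Tubes and the bypass relation}\label{tubes}
Let $B$ be a rectangle with rounded corners. An $S^1$-invariant contact structure on $B\times S^1$ is the kernel of $f\,d\theta+\beta$, where $f$ and $\beta$ are a function and a 1-form on $B$. Its dividing set with respect to $\bdry_\theta$ is $\Gamma=f^{-1}(0)$. If $\Gamma$ meets $\bdry B$ transversely in six points, then $\bdry B\times S^1$ is convex with six longitudinal dividing curves.

Mark points $l_1,l_2,l_3$ on the left side of $B$ and $r_1,r_2,r_3$ on the right side, from bottom to top. Consider three ways of joining them by disjoint arcs:
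$$
\begin{array}{c|ccc}
\Gamma_0 & l_1r_1 & l_2r_2 & l_3r_3\\
\Gamma_1 & l_1l_2 & l_3r_1 & r_2r_3\\
\Gamma_2 & l_2l_3 & l_1r_3 & r_1r_2
\end{array}
$$
A {\it tube} in a contact manifold is an embedded copy of $B\times S^1$ on which the contact structure is $S^1$-invariant with dividing set $\Gamma_0$. The two regions between consecutive arcs of $\Gamma_0$ are its {\it strips}. A strip is {\it capped} on a given side by $\Gamma_i$ if its two marked points on that side are joined by an arc of $\Gamma_i$. Each of $\Gamma_1$ and $\Gamma_2$ caps one strip on the left and the other strip on the right, and they do so in opposite ways.

Let $\zeta_0$ be the contact structure on a tube. There are $S^1$-invariant contact structures $\zeta_1,\zeta_2$ with dividing sets $\Gamma_1,\Gamma_2$ which agree with $\zeta_0$ near the boundary (cf.\ \cite{Lutz}). To construct $\zeta_i$, first extend over a neighborhood of $\Gamma_i$. On each complementary region we must then extend $\beta/f$ to a primitive of an area form. Stokes' theorem gives no obstruction, because the region abuts $\Gamma_i$, near which the area is infinite. To {\it resolve} the tube is to replace $\zeta_0$ by $\zeta_1$ or $\zeta_2$.

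\begin{thm}[\cite{HKM,GH}; see also \cite{Massot}]\label{tqft}
Let $V$ be a tube in a closed connected contact manifold $(M,\xi)$, and let $c(\zeta_i)$ be the contact class of $\zeta_i$ in the sutured Floer homology $SFH(-V)$ with integer coefficients.
\begin{enumerate}
\item $c(\zeta_0)$ is a linear combination of $c(\zeta_1)$ and $c(\zeta_2)$.
\item There is a homomorphism $SFH(-V)\to\widehat{HF}(-M;\Z[H_2(M)])$ which takes each $c(\zeta_i)$ to $\ct(\xi|_{M\setminus V}\cup\zeta_i)$, up to a unit.
\end{enumerate}
\end{thm}

Part (1) is the bypass relation of \cite[Section 7]{HKM}. Part (2) is the gluing theorem of \cite{HKM}, in the twisted form of \cite{GH}, applied to the inclusion of $V$ into the complement of a Darboux ball. No twisting is needed on $V$, since $H_2(V)=0$.

\begin{prop}\label{choice}
If $\ct(\xi)\neq0$, then any finite collection of disjoint tubes in $(M,\xi)$ can be resolved simultaneously so that the result is tight.
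\end{prop}

\begin{proof}
By Theorem~\ref{tqft}, one of the two resolutions of the first tube has $\ct\neq0$. The remaining tubes are unchanged, so we may continue in the same way. The final contact structure has $\ct\neq0$, and is tight by Theorem~\ref{OS}.
\end{proof}

\section{The proof of the main results}\label{mainresult}

\subsection{The graph manifolds $M_p$}\label{manifolds}
Take a regular right-angled hyperbolic 22-gon $\Pi$ and double it along alternate sides. The result $\Sigma$ is a sphere with eleven geodesic boundary components $c_1,\dots,c_{11}$, and $\chi(\Sigma)=-9$. The sides along which we doubled are the {\it seams} $\sigma_1,\dots,\sigma_{11}$, where $\sigma_i$ joins $c_i$ to $c_{i+1}$. Orient $\Sigma$, and give each $c_i$ the boundary orientation.

The first homology of the unit tangent bundle of $\Sigma$ is generated by the fiber and the tangent lifts of the $c_i$. The only relation says that these lifts add up to $\chi(\Sigma)$ times the fiber. There is therefore a homomorphism to $\Z/9$ which sends the fiber to $1$ and each tangent lift to $0$. Let $P$ be the corresponding 9-fold cover. It is a circle bundle over $\Sigma$, and it inherits parallel transport and the canonical contact form $\alpha$. The fibers are Legendrian, and the Reeb flow is the lifted geodesic flow.

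Near $c_i$, let $s$ be the distance to $c_i$ and $\theta$ the arclength coordinate of the nearest point of $c_i$. Over this collar, the angle from $\bdry_\theta$ to a unit vector lifts to a coordinate $z\in\R/18\pi\Z$ on $P$, which we call the {\it height}. We have
\begin{equation}\label{collar}
\alpha=\cosh s\,\cos z\,d\theta+\sin z\,ds.
\end{equation}
Parallel transport along $c_i$ preserves the height. Parallel transport along a geodesic arc which is perpendicular to $\bdry\Sigma$ at both ends adds an odd multiple of $\pi$. On each collar we are free to add a multiple of $2\pi$ to $z$. We use this freedom to arrange that transport along each of $\sigma_1,\dots,\sigma_{10}$ adds $9\pi$.

Fix $p\geq2$, and take copies $P_a$ of $P$ indexed by $a\in\Z/p$. Over each $c_i$, make the identification
$$(\theta,z)\in\bdry P_a\ \sim\ (\theta,-z)\in\bdry P_{a+1}\qquad\mbox{for } 0\leq z\leq 9\pi.$$
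The quotient is a closed 3-manifold $M_p$. All $p$ copies meet along the link $S$ formed by the circles $s=0$, $z\in\{0,9\pi\}$. The map $(s,\theta,z)\mapsto(-s,\theta,-z)$ preserves (\ref{collar}), so $\alpha$ defines a smooth contact form on $M_p\setminus S$. We use it to orient $M_p$.

The $p$ collars over $c_i$ fit together to form $Q\times S^1$, where $Q$ is a sphere with $p$ holes and $S^1$ is the $\theta$-circle. This circle is not a fiber of the $P_a$. So for $p\geq3$, the manifold $M_p$ is irreducible, and its JSJ pieces are $p$ copies of $P$ and eleven copies of $Q\times S^1$.

\subsection{Description as a geodesic flow}
The Reeb field of $\alpha$ extends over $S$ by $\pm\bdry_\theta$. Call the extended field $R$. Flows assembled from pieces of geodesic flows go back to Handel and Thurston \cite{HT}; see \cite{BF} for examples with singular orbits on graph manifolds.

Let $Z$ consist of $p$ copies $\Sigma_a$ of $\Sigma$, glued by the identity along their boundaries. It is locally CAT$(-1)$ by the gluing theorem \cite[Chapter II.11]{BH}, so its universal cover $\widetilde Z$ is CAT$(-1)$. The bundle projections combine to give a map $M_p\to Z$.

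\begin{lem}\label{geodesic}
Every orbit of $R$ projects to a unit speed local geodesic in $Z$.
\end{lem}

\begin{proof}
This is clear in the interior of $P_a$. An orbit tangent to $\bdry P_a$ projects to a boundary geodesic. An orbit which leaves $P_a$ transversely enters $P_{a\pm1}$, and near the crossing it projects to a geodesic of the closed hyperbolic surface $\Sigma_a\cup\Sigma_{a\pm1}$. This surface is locally convex in $Z$.
\end{proof}

\subsection{The tight contact structure}\label{smoothing}
We now smooth $\alpha$ along $S$. To treat both theorems at once, let $K\subset M_p\setminus S$ be a link of closed orbits of $R$, possibly empty, and let $N\to M_p$ be a finite cover which may be branched along $K$. Let $\Lambda\subset N$ be the preimage of $S\cup K$. We continue to write $\alpha$ and $R$ for the pullbacks. The smoothing is a variant of the usual one for branched covers \cite{Gonzalo}.

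Near each component of $\Lambda$ there are coordinates $(t,r,\varphi)$, with $\varphi\in\R/2\pi\kappa\Z$ for some $\kappa>0$, in which
$$\alpha=dt+\tfrac12r^2d\varphi+\eta.$$
Here, on each small sector, $\eta$ is the restriction of a smooth form which vanishes to second order along $r=0$. Indeed, near the circle $s=z=0$, put $y=\sin z$ and $t=\theta+sy/2$, and let $(r,\varphi)$ be polar coordinates in the $(y,s)$-plane. Then
$$\eta=(\cosh s\cos z-1)\,d\theta,$$
and $\kappa=p/2$ because each $P_a$ contributes a half-plane. The circles $z=9\pi$ are treated in the same way, with $\theta$ and $y$ replaced by their negatives. Near $K$, the neighborhood theorem for transverse knots gives $\alpha=h\,(dt+\frac12r^2d\varphi)$ with $h=1$ on $K$, and $dh=0$ there because $K$ consists of Reeb orbits. These coordinates lift to $N$ after a multiple of $t$ is added to $\varphi$, and over $K$ the number $\kappa$ is the branching order.

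Give $N$ the smooth structure in which $(\sqrt\kappa\,r,\varphi/\kappa)$ are ordinary polar coordinates. Then $dt+\frac12r^2d\varphi$ is a smooth contact form. The field $R$ is Lipschitz, since $R-\bdry_t$ is smooth on sectors and vanishes on the axis. Choose a cutoff function $\rho$ which is $0$ near $0$ and $1$ on $[1,\infty)$. Near $\Lambda$, replace $\alpha$ by
$$\alpha_\eps=dt+\tfrac12r^2d\varphi+\rho(r/\eps)\,\eta.$$
The last term is $O(r^2)$ and its exterior derivative is $O(r)$, uniformly in $\eps$. So for small $\eps$ the form $\alpha_\eps$ is a smooth contact form on $N$, and its Reeb field $R_\eps$ is $\bdry_t+O(r)$ near $\Lambda$. In particular, $R_\eps\to R$ uniformly as $\eps\to0$. Near the preimage of $S$, the form $\alpha_\eps$ is still invariant under $\bdry_\theta$.

We put $\xi_N=\ker\alpha_\eps$ for small $\eps$, and write $\xi_p$ when $N=M_p$ and $K=\emptyset$. By Gray's theorem the isotopy class does not depend on $\eps$. The construction commutes with passing to a further finite cover of $N$.

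\begin{prop}\label{hypertight}
For all sufficiently small $\eps$, the form $\alpha_\eps$ is hypertight. Hence $\xi_N$ is universally tight.
\end{prop}

\begin{proof}
We use the local-to-global principle in the Gromov hyperbolic space $\widetilde Z$ \cite[Chapitre 3]{CDP}. It provides a number $L$ such that every path $\gamma:\R\to\widetilde Z$ with
\begin{equation}\label{local}
\bigl|\,d(\gamma(u),\gamma(u'))-|u-u'|\,\bigr|\leq1\qquad\mbox{whenever }|u-u'|\leq L
\end{equation}
is a quasi-geodesic, and in particular is unbounded.

Since $R$ is Lipschitz and $R_\eps\to R$ uniformly, the flows converge uniformly on $[0,L]\times N$. By Lemma~\ref{geodesic}, once $\eps$ is small, every orbit of $R_\eps$ in the universal cover of $N$ projects to a path satisfying (\ref{local}). A contractible closed orbit would give a bounded such path.
\end{proof}

\subsection{A null-homotopic chain of tubes}\label{chain}
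In one copy of the polygon $\Pi\subset\Sigma$, draw the five common perpendiculars which join $c_1,c_3,c_5,c_7,c_9$ cyclically. They are disjoint from one another and from the seams, since all of these arcs are the geodesic representatives of disjoint, pairwise non-isotopic essential arcs. Together with five subarcs of $\bdry\Sigma$, they bound a right-angled decagon $D$. Its area is $3\pi$.

By the Gauss--Bonnet theorem, parallel transport around $\bdry D$ rotates vectors through a total angle of $\pm3\pi$, measured in a trivialization over $D$. Orient $\bdry D$ so that this angle is $-3\pi$. Start on $c_1$ at height $3\pi/2$, and transport once around $\bdry D$. Let $d_1,\dots,d_5$ be the perpendiculars in the order traversed. Let
$$h_0=3\pi/2,\quad h_1,\quad h_2,\quad h_3,\quad h_4,\quad h_5=-3\pi/2$$
be the heights at the successive visits to $\bdry\Sigma$. They all lie in $\pi/2+\pi\Z$. The first and last visits are to $c_1$, and the other four are to $c_3,c_5,c_7,c_9$ in some order.

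Choose $b>0$ so small that the collars $s\leq3b$ are disjoint and meet the seams and the $d_j$ only in their end segments. From now on $\eps$ is much smaller than $b$. For $j=0,\dots,5$, over the collar of the $j$th visit, put
$$V_j=\{\,b\leq s\leq2b,\ |z-h_j|\leq5\pi/4\,\}\subset P,$$
with corners rounded. By (\ref{collar}), $V_j$ is a tube, with dividing arcs at heights $h_j-\pi$, $h_j$ and $h_j+\pi$. The six tubes are disjoint. Write $V_j^a$ for the copy of $V_j$ in $P_a$.

We link these tubes by a loop $\lambda\subset M_p$. Fix a point $\theta_0$ on the side of $D$ which lies in $c_1$. Inside $P_a$, the loop starts in $V_0^a$ at $\theta=\theta_0$ and follows the transported vector around $\bdry D$, ending in $V_5^a$ at $\theta=\theta_0$. The portions over $\bdry\Sigma$ are pushed at constant height into the tubes. The loop then crosses the gluing annulus along the arc $\theta=\theta_0$, $|z|=3\pi/2$, which leads from $V_5^a$ to $V_0^{a-1}$. After $p$ repetitions it closes up.

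\begin{lem}\label{null}
The loop $\lambda$ is null-homotopic in the complement of the part of $M_p$ which lies over the seams.
\end{lem}

\begin{proof}
The total rotation around $\bdry D$ is $-3\pi$. So the path from $V_0^a$ to $V_5^a$ is homotopic over $D$, with fixed endpoints, to the segment of a fiber which descends from $z=3\pi/2$ through $z=0$ to $z=-3\pi/2$. These $p$ segments and the $p$ crossing arcs bound a $2p$-gon in the slice $\theta=\theta_0$, centered at the point $s=z=0$ of $S$. Neither these homotopies nor the polygon passes over a seam.
\end{proof}

\subsection{Vanishing of the contact invariant}

\begin{prop}\label{vanish}
Let $p$ be odd. Suppose that $K$ lies over the seams and is disjoint from all the $V_j^a$. Then $\ct(\xi_N)=0$ for every finite cover $N\to M_p$ which is branched at most along $K$.
\end{prop}

\begin{proof}
Suppose $\ct(\xi_N)\neq0$. Every component of the preimage of a $V_j^a$ is a tube in $N$. By Proposition~\ref{choice}, we can resolve all of them and obtain a tight contact structure $\zeta$.

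Call a strip of one of these tubes {\it positive} or {\it negative} according to the sign of $\cos z$ on it. Call $s=2b$ the {\it inner} side and $s=b$ the {\it outer} side. Each tube of $N$ has been resolved in one of two {\it states}:
$$
\begin{array}{c|cc}
\mbox{state} & \mbox{capped on the inner side} & \mbox{capped on the outer side}\\
\hline
+ & \mbox{positive strip} & \mbox{negative strip}\\
- & \mbox{negative strip} & \mbox{positive strip}
\end{array}
$$
We compare the states of consecutive tubes along a lift $\tilde\lambda$ of $\lambda$. The surfaces used for this are disjoint from $K$, and we take $\eps$ so small that they miss the smoothing along $K$.

\s\n
{\bf Step 1.} (The state is preserved from $V_{j-1}^a$ to $V_j^a$.)
Let $A\subset P_a$ be the annulus over $d_j$, cut off at $s=b/2$ at both ends. Its boundary consists of Legendrian fibers. Choose a vector field $w$ on $\Sigma$ near $d_j$ which is nonzero, perpendicular to $d_j$, and equal to $\pm\bdry_\theta$ in the two collars. The signs at the two ends are opposite, because the boundary orientations at the endpoints of an arc point to opposite sides of the arc.

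Identify unit vectors with cooriented contact elements. Then $w$ lifts to a contact vector field transverse to $A$, and the value of $\alpha$ on this field at a unit vector $v$ is $\langle v,w\rangle$. Thus $A$ is convex, and its dividing arcs consist of the vectors tangent to $d_j$. These vectors are parallel along $d_j$. By the choice of heights, the three dividing arcs which leave the inner side of $V_{j-1}^a$ are exactly those which arrive at the inner side of $V_j^a$. The sign of $\langle v,w\rangle$ is constant between adjacent dividing arcs. Hence the positive strip of either tube is joined to the negative strip of the other.

The preimage of $A$ in $N$ is also convex for $\zeta$, since the contact vector field is $\pm\bdry_\theta$ on the tubes and the resolutions are $S^1$-invariant. Its dividing set changes only inside the tubes, where $\Gamma_0$ is replaced by $\Gamma_1$ or $\Gamma_2$. Consider lifts of $V_{j-1}^a$ and $V_j^a$ which are consecutive along $\tilde\lambda$. If their states were different, then on the inner side one would cap its positive strip and the other its negative strip. A single strip would then be capped at both ends, producing a dividing curve which bounds a disk. This contradicts Giroux's criterion, so the states agree.

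\s\n
{\bf Step 2.} (The state is reversed from $V_5^a$ to $V_0^{a-1}$.)
The collars $s\leq3b$ over $c_1$ form $Q\times S^1$. Take a section of this circle bundle which is given by $\theta=\theta_0$ outside a small neighborhood of $S$. It has Legendrian boundary and is transverse to the contact vector field $\bdry_\theta$. Its preimage in $N$ is again convex for $\zeta$.

The three dividing arcs which leave the outer side of $V_5^a$ arrive at the outer side of $V_0^{a-1}$. The gluing $z\mapsto-z$ preserves $\cos z$, so this time each strip is joined to the strip of the same sign. If two lifts which are consecutive along $\tilde\lambda$ had the same state, a strip would be capped at both ends, and $\zeta$ would be overtwisted. So the states differ.

\s\n
{\bf Step 3.} (Going around the chain.)
By Lemma~\ref{null}, $\lambda$ is null-homotopic in $M_p\setminus K$. Therefore $\tilde\lambda$ closes up after traversing $\lambda$ once. By Steps 1 and 2, the state changes exactly $p$ times along the way. This is impossible when $p$ is odd.
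\end{proof}

\subsection{Proof of Theorem \ref{parity}}

\begin{proof}
Universal tightness is Proposition~\ref{hypertight}. For odd $p$, apply Proposition~\ref{vanish} with $K=\emptyset$, and then Theorem~\ref{OS}.

Now let $p=2q$. The manifold $M_2$ covers the unit tangent bundle of the double of $\Sigma$. Let $\psi$ be the pullback of the Levi-Civita connection form; in our coordinates, $\psi=dz-\sinh s\,d\theta$. It satisfies $\psi(R)=0$ and $\psi\wedge d\psi=-\alpha\wedge d\alpha$. For a large constant $C$, the form $\beta=\alpha+C\psi$ is thus a negative contact form on $M_2$ with $\beta(R)=1$.

Reducing the index $a$ modulo $2$ gives a covering $M_p\to M_2$ branched along $S$. Near $S$ it just reduces $\varphi$ modulo $2\pi$. Make it into a smooth map $g$ by replacing $r$ with an increasing function of $r$ which has derivative at most $2$, is a multiple of $r^q$ near $0$, and equals $r$ for $r\geq\eps$. Then $g^*\beta\wedge d(g^*\beta)\leq0$, and $g^*\beta(R_\eps)=1$ outside the set $r\leq\eps$. Inside this set, $g^*\beta$ is bounded independently of $\eps$, and $R_\eps=\bdry_t+O(\eps)$. So $g^*\beta(R_\eps)=1+O(\eps)$ there. Lemma~\ref{transverse} now applies to $M_p$ and to each of its finite covers.
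\end{proof}

\subsection{Modifications for hyperbolic manifolds}
Let $p=3$. We need a link $K$ as in Proposition~\ref{vanish} whose complement is hyperbolic.

Fix $1\leq i\leq10$ and $z\in\{\pi/2,5\pi/2,9\pi/2,13\pi/2,17\pi/2\}$. Consider the orbit which starts in $P_0$ at height $z$ over the endpoint of $\sigma_i$ on $c_i$. It runs over $\sigma_i$ and reaches $c_{i+1}$ at height $z+9\pi$. It then enters $P_{-1}$ and returns over $\sigma_i$, reaching $c_i$ at height $-z$. There it enters $P_{-2}$ at height $z$. After six segments it closes up, having run over each of the three copies of $\sigma_i$ in $Z$ once in each direction.

The five choices of $z$ use disjoint sets of heights. At most one of $c_i$ and $c_{i+1}$ carries tubes. A single tube contains three heights in $\pi/2+\pi\Z$, so it excludes at most three choices, and $V_0\cup V_5$ excludes only two. We can therefore choose such an orbit $K_i$ disjoint from all the tubes. Put $K=K_1\cup\dots\cup K_{10}$. Its components project to primitive closed geodesics in $Z$ with pairwise distinct images.

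The next lemma adapts to our setting the fact that the tangent lift of a filling geodesic has hyperbolic complement (see \cite{FH}, where the argument is credited to Calegari).

\begin{lem}\label{hyperbolic}
The complement $M_3\setminus K$ has a complete hyperbolic metric of finite volume.
\end{lem}

\begin{proof}
Since $M_3$ is irreducible and no $K_i$ is contractible, $M_3\setminus K$ is irreducible. It is not Seifert fibered, because its Dehn filling $M_3$ is irreducible and not Seifert fibered. By Thurston's hyperbolization theorem \cite{Thurston}, it suffices to show that every embedded incompressible torus $T\subset M_3\setminus K$ is peripheral.

\s\n
{\bf Step 1.} (The complement in the universal cover.)
Let $\widetilde K$ be the preimage of $K$ in the universal cover $\widetilde M$ of $M_3$. The orbits of $R$ project to unit speed geodesics in $\widetilde Z$, so the flow is a free and proper $\R$-action on $\widetilde M$. It has local cross-sections which are disks. Hence $\widetilde M\setminus\widetilde K$ is an $\R$-bundle over a noncompact surface, and the group
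$$G=\pi_1(\widetilde M\setminus\widetilde K)=\ker\bigl(\pi_1(M_3\setminus K)\to\pi_1(M_3)\bigr)$$
is free.

\s\n
{\bf Step 2.} ($T$ is compressible in $M_3$.)
Otherwise $T$ is isotopic in $M_3$ to a vertical torus in a JSJ piece. Since $Q$ is a pair of pants, we may take this torus $T'$ to lie in some $P_a$. It lies over a curve $\gamma$ which is either an interior closed geodesic or a curve $s=b$. The seams $\sigma_1,\dots,\sigma_{10}$ cut $\Sigma$ into a disk, so one of them, say $\sigma_i$, crosses $\gamma$.

Lift a point of $K_i\cap T'$ to $\widetilde M$, and let $\ell$ and $\widetilde T'$ be the line and the plane through it which cover $K_i$ and $T'$. In $\widetilde Z$, the image of $\ell$ is a geodesic which meets the image of $\widetilde T'$ exactly once and diverges from it in both directions. So the two ends of $\ell$ lie on opposite sides of $\widetilde T'$ and go arbitrarily far from it. The corresponding lift of $T$ differs from $\widetilde T'$ by an isotopy which moves points a bounded distance. It must therefore meet $\ell$, contradicting $T\cap K=\emptyset$.

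\s\n
{\bf Step 3.} ($T$ is peripheral.)
A compressible torus in an irreducible manifold lies in a ball or bounds a solid torus. In the first case $\pi_1(T)$ would inject into the free group $G$. So $T$ bounds a solid torus $W$, and $W$ contains some component $K_i$.

Every component of $K$ in $W$ is homotopic to a power of the core. Closed geodesics in $Z$ are unique in their free homotopy classes, and those given by $K$ are primitive and have distinct images. Hence $K\cap W=K_i$, and $K_i$ generates $\pi_1(W)$.

Let $\widetilde W\cong D^2\times\R$ be a lift of $W$. It contains exactly one line of $\widetilde K$, so $H_1(\widetilde W\setminus\widetilde K)\cong\Z$. Since $T$ is incompressible, $\pi_1(\widetilde W\setminus\widetilde K)$ injects into $G$. It is therefore free, and so is infinite cyclic. Thus $\pi_1(W\setminus K_i)$ is an extension of $\Z$ by $\Z$. The exterior of $K_i$ in $W$ is orientable and irreducible and has two boundary tori, so it is $T^2\times[0,1]$.
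\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $O_n$ be the orbifold with underlying space $M_3$ and cone angle $2\pi/n$ along $K$. By Lemma~\ref{hyperbolic} and the hyperbolic Dehn filling theorem for orbifolds \cite{DM}, $O_n$ is hyperbolic for all large $n$. By Selberg's lemma it is finitely covered by a closed hyperbolic manifold $N_n$, which is then a finite cover of $M_3$ branched along $K$.

The contact structure $\xi_{N_n}$ satisfies (1) by Proposition~\ref{hypertight}. Every finite cover of $N_n$ is again a finite cover of $M_3$ branched along $K$. So (2) follows from Proposition~\ref{vanish} and Theorem~\ref{OS}.

Finally, the volumes of the $O_n$ converge to the volume of $M_3\setminus K$ and are strictly smaller than it \cite{DM}. The volumes in a single commensurability class have no accumulation point \cite{Borel}, so the $N_n$ lie in infinitely many classes.
\end{proof}

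\n
{\it Remark.} The unsmoothed flow of $R$ on $N_n$ is not transverse to any $C^2$ foliation, even after passing to a finite cover. Such a foliation would be transverse to $R_\eps$ for small $\eps$, and the proof of Lemma~\ref{transverse} would then produce a weak filling of that cover.

\section{Further Questions}

Our examples were built around the obstruction. The proof of Proposition~\ref{vanish} uses only finitely many solid tori, bands between them, and one null-homotopy, so the same configuration may well occur elsewhere.

\begin{question}
Does every closed hyperbolic 3-manifold have a finite cover which carries a universally tight contact structure with no weakly fillable finite cover?
\end{question}

The examples of \cite{BE} come from open books with pseudo-Anosov monodromy, and we do not know whether they contain such a configuration.

\begin{question}
Suppose an open book has pseudo-Anosov monodromy and all of its fractional Dehn twist coefficients are large. Does the supported contact structure have a weakly fillable finite cover?
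\end{question}

For the manifolds $M_p$, the twisted contact invariants of the finite covers determine virtual fillability. This suggests a replacement for the question of \cite{EH}.

\begin{question}
If $\ct(\xi)$ is nonzero in every finite cover, is some finite cover weakly fillable?
\end{question}

\end{document}
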